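\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\defi}{def}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Kneser's conjecture in dimension four fails for torsion-free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed smooth $4$-manifolds with torsion-free hyperbolic fundamental group $G*\Z$ that are not homotopy equivalent to any non-trivial connected sum. Infinitely many of them become diffeomorphic after adding one copy of $S^2\times S^2$. They are detected by the determinant of a Jacobian matrix of Fox derivatives, evaluated in two different characteristics.

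We also show that, for free products of torsion-free hyperbolic groups, any prescribed number of copies of $S^2\times S^2$ can be needed before a splitting appears, and that deficiency is not additive.
\end{abstract}

\maketitle

\section{Introduction}

A closed $3$-manifold whose fundamental group is a non-trivial free product is a connected sum of two non-simply connected manifolds. This is Kneser's conjecture, proved by Stallings (see \cite[Chapter 7]{He}). It holds up to homotopy for $3$-dimensional Poincar\'e complexes as well \cite{Tu}.

In dimension four the statement becomes true after connected sum with sufficiently many copies of $S^2\times S^2$, by work of Kreck, L\"uck and Teichner \cite{KLT2} and of Hillman \cite{Hi}. Without this stabilization it is false, even up to homotopy equivalence \cite{KLT1}. The homotopy counterexamples of \cite{KLT1} depend on torsion. The two free factors are finite groups of coprime orders, and the manifold has too small an Euler characteristic to be a connected sum. To our knowledge, the homotopy version of the conjecture has remained open for torsion-free groups, and also for groups $G*\Z$, where it asks for a summand with infinite cyclic fundamental group.

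The main result of this paper settles both cases.

\begin{thm}\label{main}
There are a one-ended torsion-free hyperbolic group $G$, and closed oriented smooth $4$-manifolds $M_0,M_1,M_2,\dots$ with fundamental group $G*\Z$, such that the following hold.
\begin{enumerate}
\item The manifold $M_0$ has $S^1\times S^3$ as a connected summand, and the manifolds $M_j\#(S^2\times S^2)$ are all diffeomorphic.
\item If $j\geq1$ and $M_j$ is homotopy equivalent to a connected sum of two closed topological manifolds, then one of these is a homotopy sphere.
\item No two of the $M_j$ are homotopy equivalent.
\end{enumerate}
\end{thm}

\begin{rem}
(1) The conclusion also holds for $G=\Z/6\times\Z/6$, and for the torsion-free, non-hyperbolic group
\begin{equation}\label{explicit}
G=\langle x,y,a,c,u,v\mid [x,y],\,[a,x],\,[c,x],\,[a,c],\,[u,y],\,[v,y],\,[u,v]x^{-6}\rangle .
\end{equation}
The general hypothesis is given in Proposition \ref{general}.

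\smallskip\noindent
(2) All the $M_j$ have the Euler characteristic of the connected sum $M_0$. Hence no counting argument of the kind used in \cite{KLT1} can prove part (2) of the theorem.

\smallskip\noindent
(3) Infinite families of stably diffeomorphic, homotopy inequivalent $4$-manifolds have recently been constructed by Hofmann and Nicholson \cite{HoN}. The point of Theorem \ref{main} is the failure of splitting.

\smallskip\noindent
(4) If both free factors are allowed to be one-ended, any prescribed number of stabilizations can be required, again for torsion-free hyperbolic groups. See Theorem \ref{many}.
\end{rem}

The method comes from the work of Lustig and Moriah \cite{LM} on Nielsen equivalence in Fuchsian groups. They compare two generating systems through a Jacobian matrix of Fox derivatives. They evaluate it in a representation that contains an additional variable $t$, eliminate the ambiguity caused by the relators, and take the determinant. Here the Jacobian matrix compares two systems of relators, and $t$ generates the free factor $\Z$. We evaluate in $\F_2(t)$ and in $\F_3(t)$. Each determinant is a monomial, whose degree changes when a relator is conjugated by $t$. The difference of the two degrees does not change. We turn this difference into a homotopy invariant of $4$-manifolds that vanishes in the presence of a summand $S^1\times S^3$.

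Several other ingredients have a long history. Determinants of this kind for $2$-complexes go back to the bias invariant of Metzler \cite{Me}, and were developed by means of Fox ideals by Lustig \cite{Lu1}, \cite{Lu2}. The passage from $2$-complexes to $4$-manifolds is that of Kreck and Schafer \cite{KS}; see also \cite{HaN}. The device of replacing two relators of coprime orders by their product is due to Hog, Lustig and Metzler \cite{HLM}. It is also used in \cite{KLT1} and \cite{Ni}, in each case for free products of finite groups. Reflection groups built on Moore spaces are familiar from the work of Dranishnikov \cite{Dr}.

In Section 3 we show that the device of \cite{HLM} is available for torsion-free groups. The invariant is defined in Section 4. Theorem \ref{main} is reduced in Section 5 to three lemmas, which are proved in Section 6. Section 7 treats free products of two one-ended groups.

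\section{Preliminaries}

All manifolds and complexes are connected, and $[g,h]=ghg^{-1}h^{-1}$.

\subsection{Presentations and Jacobian matrices}
Let $P=\langle S\mid R\rangle$ be a finite presentation of a group $\pi$, and let $X(P)$ be its $2$-complex. The cellular chain complex of the universal cover is a complex of left modules
$$\Z\pi^R\longrightarrow\Z\pi^S\longrightarrow\Z\pi ,$$
where the first map is the matrix of Fox derivatives $\partial r/\partial s$.

Let $P'$ be a second presentation of $\pi$ on the same generators, and write each of its relators as
$$r'=\prod_i g_i\,r_i^{e_i}\,g_i^{-1}\qquad(r_i\in R).$$
These expressions define a cellular map $X(P')\to X(P)$ that is the identity on the $1$-skeleton. On $2$-chains it sends the cell of $r'$ to $\sum_i e_i\,g_i\cdot(\text{cell of }r_i)$. The matrix of this map consists of the Fox derivatives of the $r'$ with respect to the elements of $R$, regarded as new letters. We call it the \emph{Jacobian matrix} of $P'$ with respect to $P$.

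\subsection{Determinants and torsion}
Put $\Lambda=\Z[t^{\pm1}]$ and $K_p=\F_p(t)$. The \emph{degree} of a non-zero Laurent polynomial will mean the average of its highest and lowest exponents. This extends to a homomorphism
$$\deg\colon K_p^\times\to\tfrac12\Z,\qquad\text{with}\quad\deg(ct^m)=m\quad\text{and}\quad\deg f(t^{-1})=-\deg f(t).$$

Let $C$ be a finite chain complex over a field, with bases $c_i$ of $C_i$ and $h_i$ of $H_i(C)$. Choose bases $b_i$ of the boundaries in $C_i$. The torsion of $C$ is
$$\tau(C)=\prod_i[\,b_i\,h_i\,b_{i-1}/c_i\,]^{(-1)^i},$$
where $h_i$ and $b_{i-1}$ are lifted to $C_i$ and the bracket is the determinant of the change of basis. We ignore signs. The following two facts are standard \cite[\S3]{Mi}.

\begin{enumerate}
\item[(T1)] For a short exact sequence $0\to C'\to C\to C''\to0$ with compatible bases, $\tau(C)=\tau(C')\tau(C'')\tau(\mathcal H)$. Here $\mathcal H$ is the long exact homology sequence, viewed as a based acyclic complex.
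\item[(T2)] Let $f\colon C\to C'$ be a chain homotopy equivalence of finite based free $\Lambda$-complexes. If the homology bases correspond under $f$, then $\tau(C'\otimes K_p)=t^m\,\tau(C\otimes K_p)$, where $m$ does not depend on $p$.
\end{enumerate}
Fact (T2) is (T1) applied to the mapping cone of $f$. The torsion of this cone is the determinant of an invertible matrix over $\Lambda$, and so equals $\pm t^m$.

\subsection{The $4$-manifold of a presentation}
Given $P=\langle S\mid R\rangle$, take an orientable $5$-dimensional handlebody with one $0$-handle and a $1$-handle for each generator, and trivialize its tangent bundle. Attach a $2$-handle along each relator, using the unique framing for which the trivialization extends. This gives a manifold $W(P)\simeq X(P)$. Set $M(P)=\partial W(P)$. Then $M(P)$ is closed, oriented and smooth. The inclusion $M(P)\to W(P)$ is an isomorphism on fundamental groups, and $\chi(M(P))=2\chi(X(P))$.

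We use the following standard properties (compare \cite{KS}).
\begin{enumerate}
\item[(M1)] Multiplying one relator by a consequence of the others does not change the diffeomorphism type of $M(P)$.
\item[(M2)] A disjoint union of presentations gives a connected sum. A generator that occurs in no relator gives a summand $S^1\times S^3$, and a trivial relator gives a summand $S^2\times S^2$.
\end{enumerate}
For (M1), note that the operation is a sequence of handle slides, and that homotopic circles in a $4$-manifold are isotopic.

\section{Presentations with hidden torsion}

\begin{defn}
Let $P=\langle S\mid R,b_1,\dots,b_k\rangle$ be a finite presentation of a group $G$.

\smallskip\noindent
(1) The relators $b_i$ have \emph{hidden order $n$} if each $b_i^n$ is a consequence of $R$ alone.

\smallskip\noindent
(2) For a prime $p$, the presentation is \emph{$p$-minimal} if the surjection $H_2(X(P);\F_p)\to H_2(G;\F_p)$ is an isomorphism.
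\end{defn}

We need presentations with both properties. The first family is explicit.

\begin{prop}\label{expl}
Let $n\geq2$ and $k\geq1$. Take generators $y$ and $x_i,a_i,c_i,u_i,v_i$ for $1\leq i\leq k$. Put $b_i=[x_i,y]$, and let $R$ consist of the words
$$[a_i,x_i],\quad[c_i,x_i],\quad[a_i,c_i]b_i^{-1},\quad[u_i,y],\quad[v_i,y],\quad[u_i,v_i]x_i^{-n}.$$
In the presentation with relators $R,b_1,\dots,b_k$, the $b_i$ have hidden order $n$, and the presentation is $p$-minimal for every prime $p\mid n$. The group it presents is torsion-free, freely indecomposable, non-cyclic, and of cohomological dimension at most $3$.
\end{prop}

\begin{proof}
Work modulo $R$ and drop the index. The element $x$ commutes with $a$ and $c$, hence with $b$. From $xyx^{-1}=by$ we obtain $x^nyx^{-n}=b^ny$. On the other hand $y$ commutes with $u$ and $v$, hence with $x^n$. Therefore $b^n=1$.

Let $p\mid n$. All exponent sums of the relators vanish modulo $p$. So the $2$-cells form a basis of $H_2(X(P);\F_p)$, and the duals $g^*$ of the generators form a basis of $H^1(G;\F_p)$. For distinct generators $g,h$, the product $g^*\cup h^*$ evaluates on a $2$-cell, up to sign, as the coefficient of $(g-1)(h-1)$ in the Magnus expansion of its relator. Use the pairs
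$$(a_i,x_i),\ (c_i,x_i),\ (a_i,c_i),\ (u_i,y),\ (v_i,y),\ (u_i,v_i),\ (x_i,y).$$
The resulting square matrix is triangular with diagonal entries $\pm1$. Thus $H^2(G;\F_p)\to H^2(X(P);\F_p)$ is onto, which is $p$-minimality.

The group is obtained from $F(x_1,\dots,x_k)\times\langle y\rangle$ by the following amalgamations. For each $i$, attach $\langle a_i,c_i,x_i\rangle\cong\Z^3$ along $\langle x_i\rangle$, and attach $F(u_i,v_i)\times\langle y\rangle$ along $\langle[u_i,v_i],y\rangle=\langle x_i^n,y\rangle\cong\Z^2$. Hence it is torsion-free and has cohomological dimension at most $3$. Each vertex group is non-cyclic with non-trivial centre, so it fixes a vertex in the Bass--Serre tree of any free splitting. The edge groups are non-trivial, so these vertices coincide.
\end{proof}

For $n=6$ and $k=1$ this is the group (\ref{explicit}). The second family is hyperbolic.

\begin{prop}\label{hyp}
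For all $n\geq2$ and $k\geq1$ there is a one-ended torsion-free hyperbolic group of cohomological dimension at most $3$, with a presentation $\langle S\mid R,b_1,\dots,b_k\rangle$ in which the $b_i$ have hidden order $n$, and which is $p$-minimal for every prime $p\mid n$.
\end{prop}

\begin{proof}
\emph{Step 1: the group for $k=1$.}
Triangulate the Moore space $S^1\cup_nD^2$ so that the circle is a full subcomplex. Every $2$-dimensional simplicial complex has a subdivision that is flag and has no induced cycle of length four \cite{Dr}, \cite{PS}. Let $L$ be such a subdivision, with vertex set $V$. A closed simplex of $L$ meets the circle in at most one face. Its removal therefore leaves the open disc connected, and hence leaves $L$ connected.

Let $Z\subset[-1,1]^V$ be the union of all faces of the cube whose set of varying coordinates is a simplex of $L$ or is empty. We use the following facts from \cite{Da}. The complex $Z$ is aspherical, all its vertex links are copies of $L$, and $G=\pi_1Z$ has finite index in the right-angled Coxeter group of $L$. This Coxeter group is hyperbolic because $L$ has no induced $4$-cycle. It is one-ended because $L$ is connected, is not a simplex, and is separated by no simplex. So $G$ is one-ended, torsion-free and hyperbolic.

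Let $I_v$ be the edge of the factor $[-1,1]$ indexed by $v$. The assignment
$$\sigma\longmapsto\pm\bigotimes_{v\in\sigma}I_v\otimes\bigotimes_{v\notin\sigma}\partial I_v$$
is an injective chain map of degree one from the augmented chain complex of $L$ to that of $Z$. Since $H_2(L;\F_p)\neq0$ for $p\mid n$, it follows that $H_3(Z;\F_p)\neq0$ for these primes.

\emph{Step 2: the presentation.}
Call two $3$-cubes of $Z$ adjacent if they share a square that lies in no other $3$-cube. Any two triangles of $L$ are joined by a chain of triangles across edges that lie in exactly two triangles. So any two $3$-cubes with a common vertex are joined by a chain of adjacent cubes. Every edge of $Z$ lies in a $3$-cube, so the adjacency graph is connected.

Remove a small open conical neighbourhood of one vertex of $Z$, and call the result $Z^\circ$. Each truncated cube has a free face. Collapse one of them, and then collapse the other $3$-cells along a spanning tree of the adjacency graph. This shows that $Z^\circ$ is homotopy equivalent to the complex of a finite presentation $\langle S\mid R\rangle$.

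Let $b$ be a word representing the circle of the link $L\subset Z^\circ$. Then $b^n$ is a consequence of $R$. Attaching the cone on $L$ amounts, up to homotopy, to attaching a $2$-cell along $b$ and one $3$-cell. Thus
$$Z\simeq X(\langle S\mid R,b\rangle)\cup e^3 .$$
For $p\mid n$ we have $H_3(Z;\F_p)\neq0$, so the cellular boundary of $e^3$ vanishes modulo $p$. As $Z$ is aspherical, the presentation is $p$-minimal.

\emph{Step 3: general $k$.}
Amalgamate $k$ copies of $G$ along one maximal cyclic subgroup. The result is torsion-free and one-ended, and it is hyperbolic by the combination theorem \cite{BF}. A classifying space is obtained by joining $k$ copies of $Z$ by annuli. Up to homotopy it is a presentation complex together with $k$ three-cells, each with zero boundary modulo $p$. The relators are the $k$ copies of $R$, the amalgamation relators, and the $k$ copies of $b$. This presentation has the required properties.
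\end{proof}

\begin{rem}\label{finite}
The presentation $\langle x,y\mid yxy^{-1}x^{-7},\,y^6,\,x^6\rangle$ defines $\Z/6\times\Z/6$. It is $p$-minimal for $p=2,3$, since the second homology of this group with $\F_p$-coefficients has dimension $3$. The first two relators imply $x^{7^6-1}=1$. So the relator $b=x^6$ has hidden order $(7^6-1)/6$.
\end{rem}

\section{A determinant invariant of $4$-manifolds}

In this section and the next two, $G$ is a non-trivial finitely presented group that is freely indecomposable and not infinite cyclic, and
$$\pi=G*\langle t\rangle .$$
The prime $p$ is $2$ or $3$. Let $\varepsilon\colon\pi\to\Z$ be given by $\varepsilon(G)=0$ and $\varepsilon(t)=1$.

We regard $\Lambda$ and $K_p$ as local coefficient systems through $\varepsilon$. For homology, $g\in\pi$ acts on the right by $t^{\varepsilon(g)}$. For cohomology, it acts on the left by $t^{-\varepsilon(g)}$. With these conventions Poincar\'e duality is linear over the coefficients.

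The homology and cohomology of $\langle t\rangle$ with coefficients in $K_p$ vanish. By the Mayer--Vietoris sequence, the inclusion $G\subset\pi$ therefore gives isomorphisms
$$H_i(\pi;K_p)\cong H_i(G;\F_p)\otimes K_p,\qquad H^i(\pi;K_p)\cong H^i(G;\F_p)\otimes K_p\qquad(i=1,2).$$
We call a class \emph{constant} if it corresponds to an element of $H_i(G;\F_p)$ or $H^i(G;\F_p)$.

Let $M$ be a closed oriented topological $4$-manifold, with an identification $\pi_1M=\pi$. Then $H_0(M;K_p)=H_4(M;K_p)=0$. The classifying map and Poincar\'e duality give isomorphisms
\begin{equation}\label{odd}
H_1(M;K_p)\cong H_1(\pi;K_p),\qquad H^1(\pi;K_p)\cong H_3(M;K_p),
\end{equation}
and maps
\begin{equation}\label{even}
0\longrightarrow H^2(\pi;K_p)\longrightarrow H_2(M;K_p)\longrightarrow H_2(\pi;K_p)\longrightarrow0 .
\end{equation}

\begin{defn}
The manifold $M$ is \emph{admissible} if (\ref{even}) is exact for $p=2$ and $p=3$. In this case a \emph{constant basis} of $H_*(M;K_p)$ is one obtained from constant bases of the four outer groups in (\ref{odd}) and (\ref{even}), by taking images and lifts.

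Choose a finite complex homotopy equivalent to $M$, and lift its cells to the universal cover. Let $\tau_p(M)\in K_p^\times$ be the torsion of its cellular chain complex over $K_p$ with respect to a constant basis. Using the same complex and the same lifts for both primes, define
$$\delta(M)=\deg\tau_2(M)-\deg\tau_3(M).$$
\end{defn}

\section{Proof of Theorem \ref{main}}

Theorem \ref{main} follows from Proposition \ref{hyp}, with $n=6$ and $k=1$, and the next proposition. The two further groups named in the introduction are covered by Proposition \ref{expl} and Remark \ref{finite}.

\begin{prop}\label{general}
Let $G$ be as in Section 4. Suppose that $G$ has a presentation $P=\langle S\mid R,b\rangle$ that is $2$-minimal and $3$-minimal, and in which $b$ has hidden order $n$ for some $n\geq1$. Then there are manifolds $M_j$ with fundamental group $G*\Z$ that satisfy (1)--(3) of Theorem \ref{main}.
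\end{prop}

We first construct the manifolds. Replacing $n$ by $6n$, we may write $n=\alpha\beta$, where $\beta>1$ is a power of $2$ and $\alpha$ is an odd multiple of $3$. For $j\geq0$ put
$$w_j=b^{\alpha}\,t^jb^{\beta}t^{-j},\qquad P_j=\langle S,t\mid R,w_j\rangle,\qquad M_j=M(P_j).$$
Modulo $R$, the order of $b^\alpha$ divides $\beta$, and the order of $t^jb^\beta t^{-j}$ divides $\alpha$. The relator $w_j$ makes these two elements inverse to each other, so it kills both. Hence it kills $b$, and $P_j$ presents $\pi$.

The proof of the proposition rests on three lemmas, which are proved in the next section.

\begin{lem}\label{independent}
Admissibility and the number $|\delta(M)|$ depend only on the homotopy type of $M$.
\end{lem}

\begin{lem}\label{split}
If $M=N\#(S^1\times S^3)$ is admissible, then $\delta(M)=0$.
\end{lem}

\begin{lem}\label{value}
The manifold $M_j$ is admissible, and $\delta(M_j)=2j$. Moreover, any two spherical classes in $H_2(M_j;\F_2)$ have intersection number zero.
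\end{lem}

\begin{proof}[Proof of Proposition \ref{general}]
(1) The generator $t$ does not occur in the relators of $P_0$, so $M_0$ has a summand $S^1\times S^3$. Now add a trivial relator to $P_j$. Since $b$ is a consequence of $R$ and $w_j$, we may use (M1) to replace the new relator by $b$. We may then replace $w_j$ by the trivial relator. By (M2),
$$M_j\#(S^2\times S^2)\cong M(P)\#(S^1\times S^3)\#(S^2\times S^2)$$
for every $j$.

\smallskip\noindent
(2) Suppose that $M_j\simeq N\#N'$. Both summands are orientable. By uniqueness of the Grushko decomposition, one of the two fundamental groups, say $\pi_1N'$, is trivial or infinite cyclic. Then $H_2(N';\F_2)$ is spanned by spherical classes, and its intersection form is non-degenerate. Lemma \ref{value} gives $H_2(N';\F_2)=0$.

If $N'$ is simply connected, it is therefore a homotopy sphere. Otherwise it is a closed orientable $4$-manifold with fundamental group $\Z$ and second Betti number zero. Such a manifold is homeomorphic to $S^1\times S^3$ \cite[\S10.7]{FQ}. The three lemmas then give $2j=0$.

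\smallskip\noindent
(3) This follows from Lemmas \ref{independent} and \ref{value}.
\end{proof}

\section{Proof of three lemmas}

\begin{proof}[Proof of Lemma \ref{independent}]
First keep the identification of the fundamental group with $\pi$ fixed. Two constant bases differ in each dimension by a matrix with determinant in $\F_p^\times$, so they give the same degree. The orientation affects only signs.

A homotopy equivalence that respects the identifications commutes with the classifying maps and, up to sign, with Poincar\'e duality. It therefore preserves admissibility and carries constant bases to constant bases. By (T2) it changes $\deg\tau_2$ and $\deg\tau_3$ by the same amount. This argument also covers the choice of the finite complex and of the lifts of its cells.

Now change the identification by an automorphism $\theta$ of $\pi$. By the Kurosh subgroup theorem, $\theta(G)$ is conjugate to $G$. The kernel of $\varepsilon$ is the normal closure of $G$, so $\varepsilon\theta=\pm\varepsilon$. It suffices to consider the following three cases, none of which affects the exactness of (\ref{even}).

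\smallskip\noindent
(a) The automorphism is conjugation by $g\in\pi$. Then all vectors of a constant basis are multiplied by the same factor $t^{\pm\varepsilon(g)}$. So both torsions are multiplied by $t^{\pm\varepsilon(g)\chi(M)}$, and $\delta$ is unchanged.

\smallskip\noindent
(b) We have $\theta(G)=G$ and $\varepsilon\theta=\varepsilon$. Then $\theta$ preserves the coefficient systems and the sets of constant classes, and $\delta$ is unchanged.

\smallskip\noindent
(c) The automorphism fixes $G$ pointwise and inverts $t$. Its effect is to apply the field automorphism $t\mapsto t^{-1}$ to both torsions, so $\delta$ changes sign.
\end{proof}

\begin{proof}[Proof of Lemma \ref{split}]
Let $N_0\subset M$ be the complement of an open ball in $N$. By Lemma \ref{independent} we may choose the identification so that $\pi_1N_0=G$ and $t$ is represented by the circle of $S^1\times S^3$. Let $Z$ be a finite complex homotopy equivalent to $N_0$. Then
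$$M\simeq(Z\vee S^1\vee S^3)\cup e^4 .$$
In the chain complex over $\Lambda$, the cells of $Z$ have integer boundary coefficients. For suitable lifts, the remaining cells satisfy
$$\partial e^1=(t-1)e^0,\qquad\partial e^3=0,\qquad\partial e^4=\pm(t-1)e^3+(\text{a chain in }Z),$$
where $e^0$ is the base vertex.

Over $K_p$, the subcomplex spanned by $e^0,e^1$ is acyclic. So is the quotient complex spanned by $e^3,e^4$. The torsions of these two complexes have degrees independent of $p$. The remaining subquotient is $C_*(Z,e^0;\F_p)\otimes K_p$. It follows that inclusion induces isomorphisms
\begin{equation}\label{incl}
H_i(N_0;\F_p)\otimes K_p\cong H_i(M;K_p)\qquad(i\geq1).
\end{equation}
In the same way, restriction $H^i(M;K_p)\to H^i(N_0;K_p)$ is an isomorphism for $i\geq1$. By (T1), the torsion of $M$ with respect to bases taken from $H_*(N_0;\F_p)$ has degree independent of $p$.

It remains to find a constant basis that comes from $H_*(N_0;\F_p)$ under (\ref{incl}). For $i=1,2$ the map $H_i(N_0;\F_p)\to H_i(G;\F_p)$ is onto. So constant classes in $H_i(\pi;K_p)$ have lifts of this kind.

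Let $\xi\in H^i(\pi;K_p)$ be constant, with $i=1$ or $2$. Its pullback to $N_0$ lies in $H^i(N_0;\F_p)$. Since $\partial N_0=S^3$, this pullback lifts to a class $\xi_1\in H^i(N_0,\partial N_0;\F_p)$. Extend $\xi_1$ by zero to a class $\xi_2\in H^i(M;K_p)$. Then $\xi_2$ and the pullback of $\xi$ agree on $N_0$, so they are equal. The Poincar\'e dual of $\xi_2$ is the image of
$$\xi_1\cap[N_0,\partial N_0]\in H_{4-i}(N_0;\F_p).$$
This provides the remaining basis vectors. Hence $\deg\tau_2(M)=\deg\tau_3(M)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{value}]
\emph{Step 1: the torsion of $M(Q)$.}
Let $Q$ be a finite presentation of $\pi$ such that, for both primes, the maps
\begin{equation}\label{cock}
H_2(X(Q);K_p)\to H_2(\pi;K_p)\qquad\text{and}\qquad H^2(\pi;K_p)\to H^2(X(Q);K_p)
\end{equation}
are isomorphisms. Write $X=X(Q)$, $W=W(Q)$ and $M=\partial W$. The homology and cohomology of $X$ over $K_p$ are concentrated in dimensions $1$ and $2$, where they agree with those of $\pi$. We give them constant bases.

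There are chain homotopy equivalences over $\Lambda$
$$C_*(W)\simeq C_*(X),\qquad C_*(W,M)\simeq C^{5-*}(X),$$
the second by Poincar\'e--Lefschetz duality. Over $K_p$, the homology sequence of $(W,M)$ therefore breaks up into
$$H^1(X)\cong H_3(M),\qquad0\to H^2(X)\to H_2(M)\to H_2(X)\to0,\qquad H_1(M)\cong H_1(X).$$
Up to sign, the connecting maps are restriction to $M$ followed by Poincar\'e duality. So these are the maps (\ref{odd}) and (\ref{even}), and $M$ is admissible. With constant bases, the homology sequence has trivial torsion. Shifting a complex by one dimension inverts its torsion, so (T1) and (T2) give
\begin{equation}\label{product}
\tau_p(M)=t^m\,\tau\big(C_*(X;K_p)\big)\,\tau\big(C^{4-*}(X;K_p)\big),
\end{equation}
with $m$ independent of $p$.

\smallskip\noindent
\emph{Step 2: the Jacobian determinant.}
Let $P_*=\langle S,t\mid R,b\rangle$, so that $X(P_*)=X(P)\vee S^1$. Since $P$ is $2$-minimal and $3$-minimal, the maps (\ref{cock}) are isomorphisms for $P_*$. Moreover $M(P_*)=M(P)\#(S^1\times S^3)$. Hence $\delta(M(P_*))=0$ by Lemma \ref{split}.

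The Jacobian matrix of $P_j$ with respect to $P_*$ is
$$\operatorname{diag}(1,\dots,1,\ \alpha+\beta t^j).$$
Let $f\colon X(P_j)\to X(P_*)$ be the associated map. On $2$-chains over $K_p$ it has determinant
$$d_p=\alpha+\beta t^j=\begin{cases}1&\text{if }p=2,\\ \pm t^j&\text{if }p=3.\end{cases}$$
On $2$-cochains it has determinant $\bar d_p=\alpha+\beta t^{-j}$, by the conventions of Section 4. In dimensions $0$ and $1$ it is the identity.

Thus $f$ induces isomorphisms of the chain and cochain complexes over $K_p$. It also induces the identity of $\pi$. Consequently the maps (\ref{cock}) are isomorphisms for $P_j$, and $f$ matches the constant bases. The definition of torsion now gives
\begin{align*}
\tau\big(C_*(X(P_j))\big)&=d_p^{-1}\,\tau\big(C_*(X(P_*))\big),\\
\tau\big(C^{4-*}(X(P_j))\big)&=\bar d_p\,\tau\big(C^{4-*}(X(P_*))\big).
\end{align*}
The quotient $\bar d_p/d_p$ equals $1$ for $p=2$ and $t^{-2j}$ for $p=3$. By (\ref{product}),
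$$\delta(M_j)=\delta(M(P_*))+2j=2j .$$

\smallskip\noindent
\emph{Step 3: spherical classes.}
Use trivial coefficients $\F_2$. Since $\alpha+\beta$ is odd, $f$ is again an isomorphism on chains. Hence $H_2(W(P_j);\F_2)\to H_2(\pi;\F_2)$ is injective. A spherical class of $M_j$ vanishes in $H_2(\pi;\F_2)$, so it vanishes in $H_2(W(P_j);\F_2)$. Two classes in the boundary of a compact manifold that both vanish in that manifold have intersection number zero.
\end{proof}

\section{Generalizations}

The manifolds of Theorem \ref{main} split after one stabilization. When both free factors are one-ended, the presentations of Section 3 can be used in the Euler characteristic argument of \cite{HLM} and \cite{KLT1}. This shows that the stable splitting theorem of \cite{KLT2} and \cite{Hi} admits no uniform bound, even for torsion-free groups.

\begin{thm}\label{many}
For every $k\geq1$ there are one-ended torsion-free hyperbolic groups $G_2$ and $G_3$, and a closed oriented smooth $4$-manifold $M$ with fundamental group $G_2*G_3$, with the following property. The manifold $M\#l(S^2\times S^2)$ is homotopy equivalent to a connected sum of two non-simply connected closed topological manifolds if and only if $l\geq k$. For $l\geq k$ it is diffeomorphic to such a sum.
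\end{thm}

\begin{proof}
For $p=2,3$, let $Q_p=\langle S_p\mid R_p,b_{p,1},\dots,b_{p,k}\rangle$ be the presentation given by Proposition \ref{hyp} for $n=p$, and let $G_p$ be its group. Put
$$Q=\langle S_2,S_3\mid R_2,\ R_3,\ b_{2,1}b_{3,1},\dots,b_{2,k}b_{3,k}\rangle,\qquad M=M(Q).$$
Modulo $R_2$ and $R_3$ we have $b_{2,i}^2=b_{3,i}^3=1$. So the relator $b_{2,i}b_{3,i}$ kills both of its factors, and $Q$ presents $G_2*G_3$.

Add $k$ trivial relators to $Q$. By (M1) we may replace them by the $b_{2,i}$, and then replace each product $b_{2,i}b_{3,i}$ by $b_{3,i}$. Therefore
\begin{equation}\label{stab}
M\#k(S^2\times S^2)\cong M(Q_2)\#M(Q_3).
\end{equation}
This proves the statement for $l\geq k$.

Conversely, suppose that $M\#l(S^2\times S^2)\simeq N_2\#N_3$, with neither summand simply connected. By uniqueness of the Grushko decomposition we may assume that $\pi_1N_p\cong G_p$. Write $h_i=\dim H^i(G_p;\F_p)$. The space $H^2(G_p;\F_p)$ injects into $H^2(N_p;\F_p)$. Its image is isotropic for the cup product, because $H^4(G_p;\F_p)=0$. Poincar\'e duality and $p$-minimality give
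$$\chi(N_p)\ \geq\ 2-2h_1+2h_2\ =\ 2\chi(X(Q_p))\ =\ \chi(M(Q_p)).$$
Comparing with (\ref{stab}), we obtain $\chi(M)+2l\geq\chi(M)+2k$.
\end{proof}

Recall that the deficiency $\defi G$ is the maximum, over finite presentations of $G$, of the number of generators minus the number of relators.

\begin{cor}
The torsion-free hyperbolic groups of Theorem \ref{many} satisfy
$$\defi(G_2*G_3)\ \geq\ \defi G_2+\defi G_3+k .$$
\end{cor}

\begin{proof}
Every presentation of $G_p$ has deficiency at most $h_1-h_2$, and the $p$-minimal presentation $Q_p$ attains this value. The presentation $Q$ has $k$ fewer relators than the union of $Q_2$ and $Q_3$.
\end{proof}

Both proofs apply unchanged to the explicit groups of Proposition \ref{expl}. We do not know whether the number of stabilizations needed to split off $S^1\times S^3$ can be arbitrarily large.

\end{document}
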